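\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}
\title{Sharp Hardy-Littlewood-Sobolev Inequalities in Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the sharp inequalities of Lieb and Frank-Lieb from the round and CR spheres to the Furstenberg boundary of every symmetric space of noncompact type. Throughout the range of Kostant's complementary series, the best constant is Harish-Chandra's $\mathbf c$-function and the extremal functions are powers of the Poisson kernel.
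\end{abstract}
\maketitle

\section{Introduction}

The sharp Hardy-Littlewood-Sobolev inequality was proved by Lieb \cite{L} on the round sphere and by Frank and Lieb \cite{FL} on the CR sphere, where Hang and Wang \cite{HW} later found a shorter argument. Christ, Liu and Zhang \cite{CLZ1,CLZ2} treated the quaternionic and octonionic spheres. These spheres are the boundaries of the noncompact symmetric spaces of rank one, and each theorem computes the norm of a Knapp-Stein intertwining operator. Such operators exist for every semisimple Lie group. In this paper we remove the restriction on the rank.

Let $G=KAN$ be a connected semisimple Lie group with finite center and no compact factors. Let $P=MAN$ be a minimal parabolic subgroup, and let
\[
X=G/P=K/M
\]
be the Furstenberg boundary of $G/K$, with its $K$-invariant probability measure $\sigma$. The Poisson kernel is $J_g=d(g_*\sigma)/d\sigma$, $g\in G$. The open $G$-orbit in $X\times X$ has full measure and carries a $G$-invariant measure
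\[
\Delta(x,y)^{-1}d\sigma(x)d\sigma(y).
\]
We normalize it by $\Delta(eM,w_0M)=1$, where $w_0$ is the longest Weyl group element. Let $\Sigma\supset\Sigma^+$ be the restricted roots and the positive ones, $m_\beta$ their multiplicities, $\rho=\frac12\sum_{\beta\in\Sigma^+}m_\beta\beta$ and $\beta^\vee=2\beta/|\beta|^2$. With $\beta$ running over the indivisible positive roots, put
\[
d_\beta=\begin{cases}m_\beta&\text{if }2\beta\notin\Sigma,\\ m_\beta+2&\text{if }2\beta\in\Sigma,\end{cases}
\qquad s_G=\min_\beta\frac{d_\beta}{\ip{\rho}{\beta^\vee}},
\]
and recall Harish-Chandra's function
\[
\mathbf c(\nu)=c_0\prod_\beta\frac{2^{-\nu_\beta}\Gamma(\nu_\beta)}{\Gamma\left(\frac{m_\beta}4+\frac{1+\nu_\beta}2\right)\Gamma\left(\frac{m_\beta}4+\frac{m_{2\beta}+\nu_\beta}2\right)},\qquad \nu_\beta=\frac{\ip\nu\beta}{|\beta|^2},\quad\mathbf c(\rho)=1.
\]

\begin{theorem}\label{main}
Let $0<s<s_G$ and $p=2/(1+s)$. Then for all $f,h\in L^p(X)$
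\[
\left|\int_{X\times X}\frac{\overline{f(x)}h(y)}{\Delta(x,y)^{(1-s)/2}}d\sigma(x)d\sigma(y)\right|\le\mathbf c(s\rho)\|f\|_p\|h\|_p.
\]
Nonzero $f$ and $h$ give equality if and only if $f=cJ_g^{1/p}$ and $h=c'J_g^{1/p}$ for some $g\in G$ and $c,c'\in\mathbb C$.
\end{theorem}

Let $I_s$ be the operator with kernel $\mathbf c(s\rho)^{-1}\Delta^{-(1-s)/2}$. The interval $0<s<s_G$ is that of Kostant's complementary series \cite{Ko}. On it $I_s$ is positive definite, and $I_s^{-1}$ plays the role of a conformally invariant power of the Laplacian. The dual form of Theorem \ref{main} is a sharp Sobolev inequality.

\begin{corollary}\label{sob}
For $0<s<s_G$ and every $K$-finite function $u$ on $X$,
\[
\|u\|_{2/(1-s)}^2\le\ip{I_s^{-1}u}{u},
\]
with equality for constants.
\end{corollary}

For $G=SU(m+1,1)$ we have $X=\mathbb S^{2m+1}$, $s_G=1$ and $\Delta=(|1-\xi\cdot\overline\eta|/2)^{Q}$ with $Q=2m+2$. Theorem \ref{main} is then the Frank-Lieb inequality with $\lambda=Q(1-s)$. For $G=SL(n+1,\R)$, $X$ is the manifold of complete flags and $s_G=1/n$. If the flags $x,y$ are given by orthonormal bases, the kernel is
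\[
\prod_{j=1}^n|\det(x_1,\dots,x_j,y_1,\dots,y_{n+1-j})|^{s-1}.
\]
The case $n=2$ is an inequality on the Heisenberg group $\mathbb H^1$. In the coordinates $(z,t)$ of \cite{FL}, with $z=x+iy$, the convolution kernel $(t^2+|z|^4)^{-\lambda/4}$ is replaced by $|t^2-4x^2y^2|^{-\lambda/4}$. Here $2<\lambda<4$, $p=8/(8-\lambda)$, and the extremal function is, up to symmetries,
\[
\left(1+x^2+\tfrac1{16}(t+2xy)^2\right)^{-1/p}\left(1+y^2+\tfrac1{16}(t-2xy)^2\right)^{-1/p}.
\]
To our knowledge Theorem \ref{main} is new for every simple group of rank at least two. It is not a formal consequence of invariance: the analogous statement can fail for a non-minimal parabolic subgroup (see Section 6).

In higher rank the kernel is singular along Schubert varieties and $L^2(X)$ is in general not multiplicity free. So neither rearrangement nor the Funk-Hecke computation of \cite{FL} applies directly. We start instead from the Gindikin-Karpelevich factorization of $I_s$ into rank one operators acting along different fibrations of $X$. By the rank one theorems, each factor is a contraction between suitable mixed norm spaces. However, the target of one factor is not the domain of the next. We pass from one to the other without loss by means of a sharp inequality for Radon transforms between flag manifolds. An induction in the root system shows that the factors can be ordered so that every such passage goes in the right direction.

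The Radon inequality is proved by the scheme of \cite{HW}: maximizers of a subcritical problem have vanishing moments, and these supply test functions for the second variation. Summing second variations over a family of vector fields goes back to Lawson and Simons \cite{LS}. Mixed norms on the principal series appear in Cowling's work \cite{Co}.

Section 2 explains the argument for $SL(3,\R)$, where it is short. Section 3 collects the background for general groups. Section 4 proves the Radon inequality. Section 5 proves Theorem \ref{main}, together with an extension in which $s\rho$ is replaced by any regular dominant point of Kostant's range. We finish with some remarks and questions.

\section{Proof of the inequality for $SL(3,\R)$}

Here $X$ consists of the pairs $(x,\ell)$ with $x$ a point on a line $\ell\subset\mathbb{RP}^2$. Let $T_s$ be convolution with $|\sin|^{s-1}$ in $x$ for fixed $\ell$, normalized by $T_s1=1$. Let $T_s'$ be the same operator in $\ell$ for fixed $x$. The factorization recalled in Section 3 reads $I_s=T_sT'_{2s}T_s$. Let $0<s<1/2$ and $1/q=1/2+s$. Lieb's inequality on the circle gives
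\[
\|T_sf\|_{L^p_\ell L^{p'}_x}\le\|f\|_p,\qquad|\ip{T'_{2s}F}{F'}|\le\|F\|_{L^2_xL^q_\ell}\|F'\|_{L^2_xL^q_\ell},
\]
where the outer norm is written first. It therefore suffices to show that
\[
\|F\|_{L^2_xL^q_\ell}\le\|F\|_{L^p_\ell L^{p'}_x}\qquad\text{for }F\ge0.
\]
Suppose the right side is $1$ and put $h(\ell)=\|F(\cdot,\ell)\|_{p'}^p$. Then $F=\pi^{(1-s)/2}h^s$, where $\pi(x,\ell)$ and $h(\ell)$ are probability densities. Let $R$ denote the average over the lines through $x$. Two applications of H\"older's inequality give
\[
\|F\|_{L^2_xL^q_\ell}\le\left\|(R\pi)^{(1-s)/2}(Rh^{2/3})^{3s/2}\right\|_2\le\|R\pi\|_1^{(1-s)/2}\|Rh^{2/3}\|_3^{3s/2}.
\]
Busemann's intersection inequality \cite{B} in $\R^3$ says that $\|Rv\|_3\le\|v\|_{3/2}$. Hence the last expression is at most $1$.

\section{Preliminaries for general groups}

We refer to \cite[Chapters VI, VII]{Kn2} for the structure theory. Let $\mathfrak g=\fk+\fp$ be the Cartan decomposition, with the inner product given by the Killing form and the Cartan involution. We identify $\fa$ with its dual. Let $S$ be the set of simple roots and $n=\dim\fa$. Functions on quotients of $K$ are regarded as functions on $K$, and unmarked integrals are with respect to the Haar probability measure.

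If $V\subset\fa$ is spanned by roots, let $K_V$ be the centralizer of $V^\perp$ in $K$ and let $E_V$ be the average over right translations by $K_V$. The root spaces of $\Sigma\cap V$ generate a connected semisimple subgroup $G_V$ with root system $\Sigma\cap V$, and $K_V=M(K\cap G_V)$. Thus each fibre $kK_V/M$ is a copy of the Furstenberg boundary of $G_V$.

Write $g\in K\exp(H(g))N$, and for $\mu\in\fa$ put
\[
J_g^\mu(k)=e^{-\ip{\mu}{H(g^{-1}k)}},\qquad\ell_\mu(k)=\Ad(k)\mu\in\fp.
\]
Then $J_g=J_g^{2\rho}$, and $\frac d{dt}|_{t=0}J^\mu_{\exp t\xi}=\ip{\ell_\mu}\xi$ for $\xi\in\fp$.

Suppose $V$ is spanned by simple roots. Then $K/K_V=G/P_V$ for a parabolic subgroup $P_V\supset P$, and the projection of $\rho$ to $V$ is the $\rho$ of $G_V$. If $\delta_V$ is the projection of $2\rho$ to $V^\perp$, the Poisson kernel of $G/P_V$ is $E_VJ_g=J_g^{\delta_V}$. Writing $\xi\varphi(x)=\frac d{dt}|_{t=0}\varphi(\exp(t\xi)x)$, we get
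\begin{equation}\label{parts}
\int\xi\varphi=\int\varphi\,\ip{\ell_{\delta_V}}\xi\qquad\text{for }\xi\in\fp,\ \varphi\in W^{1,1}(G/P_V).
\end{equation}

\begin{lemma}\label{hm}
Let $G$ be simple and let $V\ne\fa$ be spanned by simple roots. If $0\le f\in L^1(G/P_V)$, then $\int(fJ_g^{\delta_V})^{1/2}\to0$ as $g\to\infty$. Moreover $J_g^{\delta_V}$ is constant only for $g\in K$.
\end{lemma}

\begin{proof}
The integral is a matrix coefficient of the unitary representation of $G$ on $L^2(G/P_V)$. An invariant vector would be constant, and $1$ is not invariant because $\ell_{\delta_V}\neq0$. So the integral tends to $0$ by the Howe-Moore theorem \cite{HM}. Taking $f=1$, we see that the stabilizer of the $K$-invariant measure is compact, hence equal to $K$.
\end{proof}

We next recall the intertwining operators \cite[Chapter VII]{Kn1}. Fix $\nu\in\fa$ with
\begin{equation}\label{range}
0<\ip\nu{\beta^\vee}<d_\beta\qquad\text{for all indivisible }\beta\in\Sigma^+.
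\end{equation}
For $\nu=s\rho$ this says $0<s<s_G$. Each positive system $\Phi\subset\Sigma$ has its nilpotent group $N_\Phi$ and its half sum $\rho_\Phi$. If $\Phi,\Phi'$ are positive systems with $\Phi\setminus\Phi'\subset\Sigma^+$, we define for $f\geq 0$ on $K/M$
\[
A_{\Phi',\Phi}f(k)=\int_{N_{\Phi'}\cap N_{-\Phi}}f(kz)\,dz.
\]
Here $f$ is extended to $G$ by $f(ke^\mu z)=e^{-\ip{\rho_\Phi+\nu}\mu}f(k)$ for $\mu\in\fa$, $z\in N_\Phi$. The integral converges for $f=1$, and we normalize $dz$ so that $A_{\Phi',\Phi}1=1$. This operator intertwines the actions of $G$ by left translation on the extensions defined by $\Phi$ and $\Phi'$. The Gindikin-Karpelevich factorization states that
\begin{equation}\label{gk}
A_{\Phi'',\Phi}=A_{\Phi'',\Phi'}A_{\Phi',\Phi}\qquad\text{if }\Phi\setminus\Phi',\ \Phi'\setminus\Phi''\subset\Sigma^+.
\end{equation}
If $\Phi\setminus\Phi'$ lies in a space $V$ spanned by simple roots of $\Phi$, then $A_{\Phi',\Phi}$ acts on each fibre $kK_V/M$ as the corresponding operator of $G_V$.

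We write $A_\nu=A_{-\Sigma^+,\Sigma^+}$. On the open cell $\{zP:z\in N_{-\Sigma^+}\}$ we have $\Delta(zP,w_0P)=e^{-2\ip\rho{H(z)}}$, and $d\sigma$ is a multiple of $e^{-2\ip\rho{H(z)}}dz$. The integral formula for $\mathbf c$ (\cite[Chapter IV, \S6]{He}) therefore gives
\begin{equation}\label{AI}
A_{s\rho}f(k)=I_sf(kw_0).
\end{equation}

\begin{theorem}[\cite{L,FL,CLZ1,CLZ2}]\label{one}
Theorem \ref{main} holds when $G$ has rank one.
\end{theorem}

In the notation of those papers, $Q=m_\beta+2m_{2\beta}$ and $\lambda=Q(1-s)$. Our range is $0<\lambda<Q$ in the real and complex cases, $4<\lambda<Q$ in the quaternionic case, and $12<\lambda<Q$ in the octonionic case.

Finally, let $\alpha_1\ne\alpha_2$ be simple roots. We write $K_i,P_i,E_i,\delta_i$ for the objects attached to $V=\operatorname{span}(S\setminus\{\alpha_i\})$, and $X_i=K/K_i$.

\begin{lemma}\label{smooth}
There is $\varepsilon>0$ such that $E_2E_1$ maps $W^{t,2}(K)$ boundedly to $W^{t+\varepsilon,2}(K)$ for all $t$. There are $N$ and $\eta>0$ such that $(E_1E_2E_1)^Nv\ge\eta\int v$ for all $v\ge0$.
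\end{lemma}

\begin{proof}
The groups $P_i=K_iP=PK_i$ generate $G$, so $K_1$ and $K_2$ generate $K$. Moreover $K_i=MK_i^0$, the group $M$ normalizes the identity component $K_i^0$, and $M/M^0$ is finite. Hence for large $N$ the product map $(K_1^0\times K_2^0\times K_1^0)^N\to K$ has image of positive measure. Being real analytic, it is a submersion almost everywhere. By Ricci and Stein \cite[\S2]{RS}, such a map sends a smooth measure to one with a density $\varrho$ satisfying $\|\varrho(\cdot\,k)-\varrho\|_1\le C\operatorname{dist}(k,e)^\gamma$ for some $\gamma>0$.

Let $T=E_1E_2E_1$. Then $T^N$ is the average over $M$ followed by convolution with $\varrho$, so it maps $L^2$ to $W^{\gamma/2,2}$. The $E_i$ preserve the eigenspaces of the bi-invariant Laplacian, and on each of them $\|E_2E_1\|^{2N}=\|T^N\|$. This gives the first claim.

If $\tau$ is the symmetric convolution kernel of $T^N$, then $\min(\tau,1)*\min(\tau,1)$ is continuous and positive at $e$. As $K$ is compact and connected, some convolution power of it is positive everywhere. This gives the second claim.
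\end{proof}

\section{A sharp inequality for Radon transforms}

We keep the notation of Lemma \ref{smooth}. Let $\delta$ be the projection of $2\rho$ to the plane $\Pi=(S\setminus\{\alpha_1,\alpha_2\})^\perp$. Since $\ip\delta{\alpha_i}>0$ and $\ip{\delta_i}{\alpha_i}>0$, we have
\[
\delta=c_1\delta_1+c_2\delta_2\qquad\text{with }c_1,c_2>0.
\]
From $\ip\delta{\delta_i}=|\delta_i|^2$ we get $(1-c_1)|\delta_1|^2=c_2\ip{\delta_1}{\delta_2}$ and $(1-c_2)|\delta_2|^2=c_1\ip{\delta_1}{\delta_2}$.

If $\alpha_1,\alpha_2$ belong to different simple factors, then $c_1=c_2=1$ and $E_2v=\int v$ for $v$ on $X_1$. Otherwise only one factor acts on $X_1$ and $X_2$, so in this section we assume that $G$ is simple. Then $0<\ip{\delta_1}{\delta_2}<|\delta_1||\delta_2|$, and therefore
\[
c_1,c_2<1,\qquad c:=c_1+c_2>1.
\]

\begin{theorem}\label{radon}
For probability densities $f_i$ on $X_i$ we have $\int f_1^{c_1}f_2^{c_2}\le1$. Equality holds if and only if $f_1=J_g^{\delta_1}$ and $f_2=J_g^{\delta_2}$ for some $g\in G$.
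\end{theorem}

When $X_1$ is a real projective space and $X_2$ a Grassmannian, this is the endpoint $k$-plane inequality; see Busemann \cite{B}, Christ \cite{Ch}, Drouot \cite{D} and Flock \cite{F}. For two real Grassmannians the constant was conjectured by Rubin \cite{R}.

For a pair $f=(f_1,f_2)$ of nonnegative functions on $X_1$ and $X_2$ put
\[
B(f)=\int f_1^{c_1}f_2^{c_2},\qquad\|f\|_r^r=\frac1c\sum_ic_i\int f_i^r,\qquad f_i^g=(f_i/J_g^{\delta_i})\circ g.
\]
Since $J_g^\delta=(J_g^{\delta_1})^{c_1}(J_g^{\delta_2})^{c_2}$, both $B(f)$ and $\|f\|_1$ are invariant under $f\mapsto f^g$.

We treat the subcritical and critical problems together. Let $1\le r<c$ and $\kappa\ge0$, and suppose that
\begin{equation}\label{H}
B(h)\le\|h\|_1\|h\|_r^{c-1}+\kappa\|h\|_r^c\qquad\text{for all pairs }h.
\end{equation}
We call $f$ \emph{extremal} if $\|f\|_r=1$ and $f$ gives equality in \eqref{H}. For such $f$ let $u_i=f_i^{c_i}$. The variations $f_ie^{th_i}$, with $h_i$ bounded, give
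\begin{equation}\label{EL}
E_1u_2=\psi_1(u_1),\quad E_2u_1=\psi_2(u_2),\qquad\psi_i(y)=ay^{1/c_i-1}+by^{r/c_i-1},
\end{equation}
where $a=1/c$ and $b=((c-1)\|f\|_1+c\kappa)/c>0$. The first equation also holds on $\{f_1=0\}$. Indeed, adding $t1_{\{f_1=0\}}$ to $f_1$ increases $B$ by $t^{c_1}\int_{\{f_1=0\}}E_1u_2$ and the right side of \eqref{H} by $O(t)$. The same applies to the second equation.

\begin{lemma}\label{reg}
If $f$ is extremal, then $f_i$ has a positive lower bound and $f_i^{r/2}\in W^{1,2}(K)$.
\end{lemma}

\begin{proof}
Let $\bar u_i=\min(u_i,1)$. By \eqref{EL} there is $\gamma\in(0,1)$ with $E_1\bar u_2\le C\bar u_1^\gamma$ and $E_2\bar u_1\le C\bar u_2^\gamma$. Iterating with Jensen's inequality, we get $(E_1E_2E_1)^N\bar u_1\le C\bar u_1^{\gamma^{2N}}$. As $B(f)>0$, Lemma \ref{smooth} bounds $u_1$ from below, and then \eqref{EL} bounds $u_2$ from below.

Fix $Z\in\fk$. The functions $\tilde u_i=u_i(\exp(tZ)\,\cdot)$ also solve \eqref{EL}. Put
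\[
U_i=\max(u_i,\tilde u_i),\quad h_i=\frac{u_i-\tilde u_i}{U_i},\quad w_i=U_i^{r/c_i},\quad d^2=\sum_i\int w_ih_i^2.
\]
All constants below are independent of $t$. Since $w_ih_i^2\le C(u_i-\tilde u_i)(\psi_i(u_i)-\psi_i(\tilde u_i))$, equation \eqref{EL} gives
\begin{equation}\label{d2}
d^2\le C\int U_1U_2h_1h_2.
\end{equation}
By \eqref{EL} and the lower bounds, $U_1E_1U_2\le Cw_1$ and $U_2E_2U_1\le Cw_2$. So the form $\int U_1U_2\varphi_1\varphi_2$, with $\varphi_i$ a function on $X_i$, is bounded on $L^1(w_1)\times L^\infty$ and on $L^\infty\times L^1(w_2)$. By \eqref{H} it is bounded on $L^{r/c_1}(w_1)\times L^{r/c_2}(w_2)$. Because $r<c$, interpolation bounds it on $L^q(w_1)\times L^q(w_2)$ for some $q<2$.

Let $v_i=\min(u_i,L)-\min(\tilde u_i,L)$. Then $|v_i|\le\min(U_i,L)|h_i|$, and $v_i=U_ih_i$ where $U_i\le L$. By H\"older's inequality,
\[
\left|\int U_1U_2h_1h_2-\int v_1v_2\right|\le Cd^2\max_i\Big(\int_{\{U_i>L\}}w_i\Big)^{1/q-1/2}.
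\]
The last integral is at most $2\int_{\{u_i>L\}}f_i^r$. So we can fix $L$ so large that \eqref{d2} implies $d^2\le C\int v_1v_2$. Now $\|v_i\|_2\le Cd$ and $\|v_1\|_{W^{-1,2}}\le C|t|$. By Lemma \ref{smooth}, for every $\eta>0$
\[
d^2\le Cd\,\|E_2E_1v_1\|_2\le Cd\,(\eta d+C_\eta|t|).
\]
Hence $d\le C|t|$. As $|u_i^{r/(2c_i)}-\tilde u_i^{r/(2c_i)}|\le Cw_i^{1/2}|h_i|$, the difference quotients of $f_i^{r/2}$ are bounded in $L^2$.
\end{proof}

\begin{proposition}\label{rigid}
If $f$ is extremal and
\begin{equation}\label{moment}
\sum_ic_i\int f_i^r\,\ell_{\delta_i}=0,
\end{equation}
then $f_1$ and $f_2$ are constant.
\end{proposition}

\begin{proof}
Let $\mathcal H=\bigoplus_iL^2(X_i,\psi_i'(u_i))$, and for $\varphi\in\mathcal H$ put
\[
\cQ(\varphi)=\sum_i\int\psi_i'(u_i)\varphi_i^2-2\int\varphi_1\varphi_2,\qquad\Lambda(\varphi)=\sum_i\int u_i^{r/c_i-1}\varphi_i.
\]
Both are continuous on $\mathcal H$. For $\cQ$ this follows from \eqref{EL} and $2|\varphi_1\varphi_2|\le\varphi_1^2u_2/u_1+\varphi_2^2u_1/u_2$. Suppose $\varphi_i=c_iu_ih_i$, with $h_i$ bounded, and $\Lambda(\varphi)=0$. By \eqref{EL}, $\cQ(\varphi)$ is the second derivative at $t=0$ of the deficit in \eqref{H} along $f_ie^{th_i}$. By density, $\cQ\ge0$ on $\ker\Lambda$.

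By Lemma \ref{reg}, the functions $u_i,\psi_i(u_i),f_i^r$ lie in $W^{1,1}$, and $\xi u=(\xi u_1,\xi u_2)\in\mathcal H$ for all $\xi\in\mathfrak g$. For $Z\in\fk$ we may differentiate \eqref{EL} to get
\begin{equation}\label{jac}
E_1(Zu_2)=\psi_1'(u_1)Zu_1,\qquad E_2(Zu_1)=\psi_2'(u_2)Zu_2,
\end{equation}
and so $\cQ(Zu)=0$.

We now compare the vector fields of $\fk$ and $\fp$. Choose an orthogonal basis of the Lie algebra of $N$ consisting of root vectors $Z_j+Y_j$, where $Z_j\in\fk$ and $Y_j\in\fp$ are unit vectors. Let $\beta_j\in\Sigma^+$ be the corresponding roots, and let $\widehat Z_j$ be the left invariant vector field on $K$ defined by $Z_j$. For a function $v$ on $X$, define $\nabla v:X\to\fk$ and $Dv:X\to\fp$ by $\ip{\nabla v}Z=Zv$ and $\ip{Dv}\xi=\xi v$. Since $kPk^{-1}$ fixes the point $kP$,
\[
\nabla v=\sum_j(\widehat Z_jv)\Ad(k)Z_j,\qquad Dv=-\sum_j(\widehat Z_jv)\Ad(k)Y_j.
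\]
Thus $\ip{Dv}{Dw}=\ip{\nabla v}{\nabla w}$ pointwise. Summing over orthonormal bases of $\fp$ and $\fk$, we obtain
\[
\sum_{\xi}\cQ(\xi u)=\sum_Z\cQ(Zu)=0.
\]
By \eqref{parts} and \eqref{moment}, $\Lambda(\xi u)=0$ for $\xi\in\fp$. So every term on the left vanishes, and $\xi u$ minimizes $\cQ$ on $\ker\Lambda$. Hence there is $z\in\fp$ such that the associated bilinear form satisfies $\cQ(\xi u,\cdot)=\ip z\xi\Lambda$ for all $\xi\in\fp$.

Let $\mu_i=\delta-\delta_i$. For smooth $\varphi$ on $X_1$, \eqref{parts} gives
\[
\cQ(\xi u,(\varphi,0))=\int\varphi\,\xi(E_1u_2)-\int\varphi\,\xi u_2=-\int\varphi u_2\ip{\ell_{\mu_1}}\xi.
\]
Therefore $E_1(u_2\ell_{\mu_1})=-u_1^{r/c_1-1}z$. We pair this with $\ell_{\delta_1}$, which is a function on $X_1$. As $\mu_1\perp\delta_1$, we find that $z\perp\Ad(K)\delta_1$. Since $\fp$ is irreducible, $z=0$. Thus
\begin{equation}\label{lin}
E_1(u_2\ell_{\mu_1})=0.
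\end{equation}

For $\mu\in\fa$ consider the $\fk$-valued operator
\[
\nabla^\mu v=[Dv,\ell_\mu]=\sum_j\ip{\beta_j}\mu(\widehat Z_jv)\Ad(k)Z_j.
\]
It is skew symmetric, because $\widehat Z_j$ annihilates $\Ad(k)Z_j$. If $\varphi$ is a smooth function on $X_1$, so is $D\varphi$, and \eqref{lin} gives $\int u_2\nabla^{\mu_1}\varphi=0$. Hence $E_1\nabla^{\mu_1}u_2=0$. Pairing with $\nabla u_1$ shows that the linear function
\[
\Theta(\mu)=\sum_j\ip{\beta_j}\mu\int\widehat Z_ju_1\,\widehat Z_ju_2
\]
vanishes at $\mu_1$. The integrals converge absolutely, as in the proof that $\cQ$ is continuous. By symmetry $\Theta(\mu_2)=0$. Since $\mu_1$ and $\mu_2$ span $\Pi$, also $\Theta(\delta_1)=0$.

But $\nabla^{\delta_1}u_1$ is a function on $X_1$, so by \eqref{jac}
\[
0=\Theta(\delta_1)=\int\ip{\nabla^{\delta_1}u_1}{E_1\nabla u_2}=\int\psi_1'(u_1)\sum_j\ip{\beta_j}{\delta_1}(\widehat Z_ju_1)^2.
\]
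Here $\ip{\beta_j}{\delta_1}>0$ unless $Z_j$ is tangent to $K_1$, in which case $\widehat Z_ju_1=0$. So $u_1$ is constant, and by \eqref{EL} so is $u_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{radon}]
Let $r_0$ be the infimum of all $r\ge1$ for which $B(h)\le C\|h\|_r^c$ holds with some $C$. By Lemma \ref{smooth} and the Sobolev embedding, the form $\int u_1u_2$ is bounded on $L^q(X_1)\times L^q(X_2)$ for some $q<2$. Interpolating with the trivial bounds, we get $r_0<c$. Let $r_0<r<c$ and
\[
\kappa=\sup\{B(h)-\|h\|_1:\|h\|_r\le1\}\in[0,\infty).
\]

The operator $E_2:L^{r/c_1}(X_1)\to L^{(r/c_2)'}(X_2)$ is compact. Indeed, let $u\ge0$ range over a bounded set. The functions $E_2\min(u,L)$ are uniformly bounded and precompact in $L^2$. For $r_0<r_1<r$, the remainders $(u-L)_+$ tend to $0$ uniformly in $L^{r_1/c_1}$ as $L\to\infty$, so their images are uniformly small. Taking weak limits of $h_i^{c_i}$, we conclude that $\kappa$ is attained at some $f$.

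Suppose $\kappa>0$. Since $c>1$, scaling shows that $\|f\|_r=1$. So \eqref{H} holds and $f$ is extremal. Applying \eqref{H} to $f^g$ gives $\|f^g\|_r\ge1$, which means that
\[
g\mapsto\sum_ic_i\int f_i^r(J_g^{\delta_i})^{1-r}
\]
has a minimum at the identity. As $r>1$, differentiation yields \eqref{moment}. By Proposition \ref{rigid} the $f_i$ are constant. Then $B(f)\le\|f\|_1^c\le\|f\|_1$, a contradiction. Therefore
\begin{equation}\label{gn}
B(h)\le\|h\|_1\|h\|_r^{c-1}\qquad\text{for }r_0<r<c.
\end{equation}

This estimate improves itself. Let $\vartheta=(c-1)/\min(c_1,c_2)<1$. Taking $h_i=1_{F_i}/|F_i|$ for sets $F_i\subset X_i$, we get
\[
\int1_{F_1}1_{F_2}\le\frac{|F_1|^{c_1}|F_2|^{c_2}}{(\min_i|F_i|)^{(c-1)(1-1/r)}}\le\left(|F_1|^{c_1}|F_2|^{c_2}\right)^{1-\vartheta(1-1/r)}.
\]
By the layer cake formula and Chebyshev's inequality, it follows that $1-1/r_0\le\vartheta(1-1/r)$. Letting $r\searrow r_0$ gives $r_0=1$. Letting $r\searrow1$ in \eqref{gn} gives $B(h)\le\|h\|_1^c$, first for bounded $h$ and then for all $h$. This is the inequality of the theorem.

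Poisson kernels clearly give equality. Conversely, let equality hold for $f$. Then $f$ is extremal with $r=1$ and $\kappa=0$, and $f_i\log f_i\in L^1$ by Lemma \ref{reg}. By Jensen's inequality and Lemma \ref{hm},
\[
\sum_ic_i\int f_i^g\log f_i^g=\sum_ic_i\int f_i\log\frac{f_i}{J_g^{\delta_i}}\ge-2\sum_ic_i\log\int(f_iJ_g^{\delta_i})^{1/2}\to\infty
\]
as $g\to\infty$. At a minimum point $g$ of this function, the extremal pair $f^g$ satisfies \eqref{moment}. So $f^g=(1,1)$, that is, $f_i=J_g^{\delta_i}$.
\end{proof}

\section{Proof of the sharp inequality in general}

Now $G$ is semisimple again and $\nu$ satisfies \eqref{range}. We will use the standard fact that a dominant vector in the span of a root system is a nonnegative combination of its simple roots.

A \emph{frame} is an orthonormal basis $e=(e_1,\dots,e_n)$ of $\fa$ such that each $V_j=\operatorname{span}(e_1,\dots,e_j)$ is spanned by roots. The roots whose last nonzero coordinate is positive form a positive system $\Phi(e)$, and each $V_j$ is spanned by simple roots of $\Phi(e)$. We write $A_{e',e}$ for $A_{\Phi(e'),\Phi(e)}$. Define the slopes
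\begin{equation}\label{slope}
s_j(e)=\frac{\ip\nu{e_j}}{\ip{\rho_{\Phi(e)}}{e_j}},\qquad\text{where}\quad\ip{\rho_{\Phi(e)}}{e_j}=\frac14\sum_{\beta\in\Sigma\cap V_j}m_\beta|\ip\beta{e_j}|.
\end{equation}
Thus $s_j$ depends only on $e_j$ and $V_j$. Reversing $e_j$ changes the sign of $s_j$ and leaves the other slopes unchanged.

For a simple root $\beta$ of $\Phi(e)$ we have $\ip{\rho_{\Phi(e)}}{\beta^\vee}=m_\beta+2m_{2\beta}>|\ip\nu{\beta^\vee}|$. Since $e_j$ is dominant for $\Phi(e)\cap V_j$, it follows that $|s_j(e)|<1$. Put $p_j(e)=2/(1+s_j(e))\in(1,\infty)$ and
\[
\cN_0^ef=|f|,\qquad\cN_j^ef=\left(E_{V_j}(\cN_{j-1}^ef)^{p_j(e)}\right)^{1/p_j(e)},\qquad\|f\|_e=\cN_n^ef.
\]

\begin{lemma}\label{exch}
Let $e\ne e'$ be frames which agree outside the positions $j-1,j$ and satisfy $\Phi(e)=\Phi(e')$. If $s_{j-1}(e)\le s_{j-1}(e')$, then $\cN_j^{e'}f\le\cN_j^ef$.

Suppose in addition that $G$ is simple, $j=n$, $s_{n-1}(e)<s_{n-1}(e')$ and $\|f\|_{e'}=\|f\|_e=1$. Then $(\cN_{n-1}^ef)^{p_n(e)}$ is a Poisson kernel of $K/K_{V_{n-1}}$, for the action of $G$ defined by $\Phi(e)$. If this kernel is constant, so is $\cN^e_{n-2}f$.
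\end{lemma}

\begin{proof}
We work on one coset of $K_{V_j}$, with the group $G_{V_j}$ and the positive system $\Phi(e)\cap V_j$. The spaces $V_{j-1}$ and $V'_{j-1}$ are obtained by omitting two different simple roots $\alpha_1$ and $\alpha_2$. So we are in the setting of Section 4, with $\Pi=\operatorname{span}(e_{j-1},e_j)$.

Let $a=1/p_{j-1}(e)$ and $b=1/p_j(e)$, and define $a',b'$ likewise from $e'$. By \eqref{slope}, the projection of $\rho_{\Phi(e)}+\nu$ to $\Pi$ is
\[
a(\delta-\delta_1)+b\delta_1=a'(\delta-\delta_2)+b'\delta_2.
\]
With $\theta=a'-a\ge0$, this gives
\[
b=a+\theta c_1,\qquad b'=a+\theta(1-c_2).
\]
We may assume that $\cN_j^ef=1$ on our coset. Let $F=\cN^e_{j-2}f$ and $h=(\cN_{j-1}^ef)^{1/b}$. Let $\pi=F^{1/a}h^{1-b/a}$, with $\pi=0$ where $h=0$. Then $h=E_1\pi$ and $\pi$ are probability densities, and $F=\pi^ah^{\theta c_1}$. Using H\"older's inequality twice,
\[
\cN_j^{e'}f=\big\|(E_2F^{1/a'})^{a'}\big\|_{1/b'}\le\big\|(E_2\pi)^a(E_2h^{c_1})^\theta\big\|_{1/b'}\le\|E_2h^{c_1}\|_{1/(1-c_2)}^\theta.
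\]
The right side is at most $1$, by Theorem \ref{radon} and duality, or trivially if $c_1=c_2=1$.

Under the additional assumptions, $\theta>0$ and all these inequalities are equalities. By Theorem \ref{radon}, $h$ is a Poisson kernel. If $h=1$, equality in the first H\"older inequality gives $\pi=E_2\pi$, as $a<a'$. Equality in the second gives $E_2\pi=1$, as $a<b'$. So $F=1$.
\end{proof}

We now order the simple roots. Suppose $\alpha_1,\dots,\alpha_{j-1}$ have been chosen. Let $U_{j-1}$ be their span, and let $\alpha^\perp$ denote the component of $\alpha$ orthogonal to $U_{j-1}$. For each remaining simple root $\alpha$, the vector $\alpha^\perp$ is dominant in $U_{j-1}+\R\alpha$, so $\ip\nu{\alpha^\perp}$ and $\ip\rho{\alpha^\perp}$ are positive. Choose $\alpha_j$ to minimize $\ip\nu{\alpha^\perp}/\ip\rho{\alpha^\perp}$, and call the minimum $\tau_j$.

Let $e^0$ be the frame obtained from $\alpha_1,\dots,\alpha_n$ by the Gram-Schmidt process. Then $\Phi(e^0)=\Sigma^+$ and $s_j(e^0)=\tau_j$. The norm $\|\cdot\|_{-e^0}$ uses the same subgroups as $\|\cdot\|_{e^0}$, with the conjugate exponents.

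\begin{theorem}\label{mixed}
For every $\nu$ satisfying \eqref{range} we have $\|A_\nu f\|_{-e^0}\le\|f\|_{e^0}$, with equality for constants.
\end{theorem}

If $\nu=s\rho$, every ordering of $S$ is allowed and all $\tau_j$ equal $s$. The two norms are then those of $L^{p'}$ and $L^p$. By \eqref{AI}, Theorem \ref{mixed} therefore contains the inequality of Theorem \ref{main}.

Call a frame $e$ \emph{$j$-admissible} if $V_i=U_i$ for $i<j$ and every root $\beta\in V_j$ with $\ip\beta{e_j}>0$ belongs to $\Sigma^+$.

\begin{lemma}\label{greedy}
If $e$ is $j$-admissible, then $s_j(e)\ge\tau_j$.
\end{lemma}

\begin{proof}
The vector $e_j$ is a positive multiple of $\beta^\perp$ for some $\beta\in\Sigma^+$. So it is a nonnegative combination of the $\alpha^\perp$, $\alpha\in S$, and $\ip\nu{e_j}\ge\tau_j\ip\rho{e_j}$.

Let $\rho'$ be the half sum, with multiplicities, of $\Sigma^+\cap V_j$. The denominator in \eqref{slope} is $\ip{\rho'}{e_j}$, and $e_j$ is dominant for $\Sigma^+\cap V_j$. So it suffices to show, for each simple root $\gamma$ of this system, that
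\[
\ip\rho\gamma\ge\ip{\rho'}\gamma=\tfrac12(m_\gamma+2m_{2\gamma})|\gamma|^2.
\]
In the sum $2\ip\rho\gamma=\sum_{\beta\in\Sigma^+}m_\beta\ip\beta\gamma$, the roots which stay positive under reflection in $\gamma$ contribute zero in total. The others satisfy $\ip\beta\gamma>0$ and include the positive multiples of $\gamma$ in $\Sigma$. The claim follows.
\end{proof}

\begin{proposition}\label{flip}
Let $e$ be $j$-admissible, and let $\hat e$ be obtained from $e$ by reversing $e_j$. Then for $f\ge0$
\[
\cN_j^{\hat e}(A_{\hat e,e}f)\le\cN_j^ef.
\]
In particular $\|A_{\hat e,e}f\|_{\hat e}\le\|f\|_e$.
\end{proposition}

\begin{proof}
By admissibility $\Phi(e)\setminus\Phi(\hat e)\subset\Sigma^+$, so the operator is defined. We use induction on $j$. For $j=1$ the claim is Theorem \ref{one} for $G_{V_1}$, applied on each fibre. Its hypothesis is \eqref{range}.

Let $j\ge2$. Project the roots in $V_j\setminus U_{j-2}$ to the plane spanned by $e_{j-1},e_j$. They lie on $2N$ rays, $N\ge2$, with unit vectors $v_i$, $i\in\mathbb Z/2N$. We number these cyclically so that $v_0=e_{j-1}$ and $\ip{v_i}{e_j}>0$ for $0<i<N$. Then $v_{i+N}=-v_i$.

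For $0\le i<N$ consider the $N$ consecutive vectors $v_{i-N+1},\dots,v_i$. We define two frames $e^{i,+}$ and $e^{i,-}$, equal to $e$ outside the positions $j-1,j$. In position $j-1$ they have the extreme vectors $v_i$ and $v_{i-N+1}=-v_{i+1}$ respectively. In position $j$ each has the unit normal in the plane which points towards the other $N-1$ vectors. Then
\[
\Phi(e^{i,+})=\Phi(e^{i,-}),\qquad e^{N-1,-}=e,\qquad e^{0,+}=\hat e.
\]
For $0<i<N$, the frame $e^{i,+}$ is $(j-1)$-admissible, and reversing its vector $v_i$ produces $e^{i-1,-}$. Consider the chain
\begin{equation}\label{chain}
e=e^{N-1,-}\to e^{N-1,+}\Rightarrow e^{N-2,-}\to\cdots\Rightarrow e^{0,-}\to e^{0,+}=\hat e.
\end{equation}
At each arrow $\Rightarrow$ we apply the intertwining operator. By induction this does not increase $\cN_{j-1}$, and hence does not increase $\cN_j$. By \eqref{gk} the product of these operators is $A_{\hat e,e}$.

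At each arrow $\to$ we keep the function and apply Lemma \ref{exch}. Let $t_i$ be the slope in position $j-1$ when the vector there is $v_i$. The hypothesis of the lemma is $t_i+t_{i+1}\ge0$ for $0\le i<N$. By Lemma \ref{greedy}, $t_i\ge\tau_{j-1}$ for $0<i<N$. Since $V_{j-1}=U_{j-1}$, we have $|t_0|=|t_N|=\tau_{j-1}$. As $N\ge2$, the hypothesis holds at every arrow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixed}]
We may assume $f\ge0$. A frame $(\pm e^0_1,\dots,\pm e^0_n)$ is $j$-admissible whenever its $j$th sign is $+$. We reverse the vectors of $e^0$ one at a time, in any order, and apply Proposition \ref{flip} and \eqref{gk}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to discuss equality. The inequality is invariant under $f\mapsto(f/J_g^{1/p})\circ g$, applied to both functions, so the stated functions are extremal. For the converse it suffices to prove that
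\begin{equation}\label{eq}
f\ge0,\quad\|I_sf\|_{p'}=\|f\|_p=1\quad\Longrightarrow\quad f=J_g^{1/p}\text{ for some }g.
\end{equation}
Indeed $I_sJ_g^{1/p}=J_g^{1/p'}$, so equality in H\"older's inequality determines $|h|$ from $|f|$. The phases are constant because the kernel is positive. We prove \eqref{eq} by induction on $n$, starting from Theorem \ref{one}.

Suppose first that $G$ is not simple. Then $X=X'\times X''$ and $I_s=I_s'\otimes I_s''$, and
\[
\|I_sf\|_{p'}\le\|I_s''f\|_{L^{p'}(X'';L^p(X'))}\le\|I_s''f\|_{L^p(X';L^{p'}(X''))}\le\|f\|_p.
\]
By induction, equality on the right gives $f(x',\cdot)=a(x')J_{g(x')}^{1/p}$. Equality in the middle step, which is Minkowski's inequality, makes $J_{g(x')}$ independent of $x'$ where $a\neq0$. Equality on the left then shows that $a$ is extremal on $X'$.

Now let $G$ be simple with $n\ge2$. Fix $\alpha\in S$ and let $W=\operatorname{span}(S\setminus\{\alpha\})$. For $\gamma\in S\setminus\{\alpha\}$, order $S$ so that $\alpha_{n-1}=\gamma$ and $\alpha_n=\alpha$. Every step in the proof of Theorem \ref{mixed} is an equality of norms, whatever the order of the reversals.

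First reverse $e^0_{n-1}$, obtaining a frame $\hat e$ and the function $\hat f=A_{\hat e,e^0}f$. Equality in Proposition \ref{flip} gives
\[
(\cN_{n-1}^{\hat e}\hat f)^p=E_Wf^p.
\]
Next reverse $e_n^0$. The first arrow of \eqref{chain} changes the slope $s_{n-1}$ from $-s$ to a number at least $s$. So the second part of Lemma \ref{exch} applies, and $E_Wf^p$ is a Poisson kernel of $G/P_W$. After moving $f$ by an element of $G$ we may assume $E_Wf^p=1$, a condition which does not involve $\gamma$. Then Lemma \ref{exch} shows that $\cN^{\hat e}_{n-2}\hat f$ is constant, for every $\gamma$.

If instead we reverse $e_1^0,\dots,e_{n-1}^0$ first, we see that on almost every fibre $kK_W/M$ the function $f$ is extremal for $G_W$. Fix such a fibre. By induction $f=J_l^{1/p}$ on it, for some $l\in G_W$. We claim that $l\in K$.

Let $\hat J$ denote the kernels of $G_W$ for the positive system $\Phi(\hat e)\cap W$. Let $\hat\rho$ be the half sum of this system and $\hat\delta$ the projection of $2\hat\rho$ to $\R e^0_{n-1}$. The first $n-1$ slopes of $\hat e$ are $s,\dots,s,-s$. So the intertwining property gives, on the fibre,
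\[
\hat f=\big(\hat J_l^{2\hat\rho}/\hat J_l^{\hat\delta}\big)^{1/p}\big(\hat J_l^{\hat\delta}\big)^{1/p'}.
\]
Since $E_{U_{n-2}}\hat J_l^{2\hat\rho}=\hat J_l^{\hat\delta}$, we get $\cN^{\hat e}_{n-2}\hat f=(\hat J_l^{\hat\delta})^{1/p'}$. Thus $\hat J_l^{\hat\delta}$ is constant. By Lemma \ref{hm}, the component of $l$ in the simple factor of $G_W$ containing $\gamma$ lies in $K$. As $\gamma$ is arbitrary, $l\in K$. Hence $f=1$ on almost every fibre, which proves \eqref{eq}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sob}]
Since $I_s$ is positive definite \cite{Ko}, the Cauchy-Schwarz inequality and Theorem \ref{main} give
\[
|\ip fu|^2\le\ip{I_sf}f\ip{I_s^{-1}u}u\le\|f\|_p^2\ip{I_s^{-1}u}u
\]
for all $K$-finite $f$. These are dense in $L^p$, and $p'=2/(1-s)$.
\end{proof}

\section{Remarks and questions}

The inequality of Theorem \ref{main} extends to $s=s_G$ by continuity. For $s_G<s<1$ the operator $I_s$ is still bounded from $L^p$ to $L^{p'}$, by H\"older's inequality between $s=s_G$ and the trivial case $s=1$. Our proof does not give the sharp constant there. For a split or complex simple group with Coxeter number $h$, for example, $s_G=1/(h-1)$, and beyond this value one of the rank one kernels becomes a positive power of the distance. We expect that $\mathbf c(s\rho)$ remains the best constant, but we have not proved it.

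It is essential that $P$ be minimal. The group $SO_0(m,2)$ acts on the compactified Minkowski space $(\mathbb S^{m-1}\times\mathbb S^1)/\pm$. The invariant inequality there has the kernel $|x\cdot y-\cos(\theta-\theta')|^{-\lambda}$ and the exponent $p=m/(m-\lambda)$. Normalize the operator to fix constants. If constants were extremal, the second variation would force its eigenvalue $E$ on $\cos2\theta$ to satisfy $|E|\le p-1$. Fix $0<\lambda<1/2$ and let $m\to\infty$. Then $x\cdot y$ concentrates at $0$, so
\[
E\to\frac{\int|\cos\theta|^{-\lambda}\cos2\theta\,d\theta}{\int|\cos\theta|^{-\lambda}\,d\theta}=-\frac\lambda{2-\lambda},
\]
while $p-1\to0$. Thus constants are not extremal for large $m$.

Finally, Hang and Wang \cite{HW} asked for all positive solutions of the Euler-Lagrange equation on the CR sphere. The same question can be asked for $I_su=u^{p-1}$ in higher rank. Theorem \ref{main} identifies the solutions which are extremal, and we do not know whether there are others.

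\end{document}
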